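\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Mr}{\mathcal{R}}
\newcommand{\Ma}{\mathcal{M}}
\newcommand{\Fi}{\mathbf{1}}
\newcommand{\vp}{v_{\parallel}}
\newcommand{\jv}{\langle v\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Strong evaporation and condensation]{Boundary layer solutions of the Boltzmann equation for strong evaporation and condensation in half-space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Knudsen layer of a hard sphere gas on an evaporating or condensing plane surface. For incoming data of arbitrary size, even in the tangential velocity, we construct nonnegative solutions of the steady Boltzmann equation which have Gaussian tails and converge to a Maxwellian at infinity. There is an evaporating solution with sonic or supersonic far field, and there is a subsonic one for every mass flux below the choking flux. Condensing solutions exist for all negative values of the mass and energy fluxes, and a supersonic far field can be prescribed under an explicit entropy condition. The spatial decay is exponential unless the far field is sonic.
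\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is concerned with the half-space problem
\begin{equation}\label{P}
\begin{cases}
v_3\partial_xF=Q(F,F),\qquad (x,v)\in\R_+\times\R^3,\\
F(0,v)|_{v_3>0}=\varphi(v),\qquad \lim_{x\to\infty}F(x,v)=M_\infty(v),
\end{cases}
\end{equation}
for hard spheres. In a suitable unit of length, $Q(F,F)=Q_+(F,F)-\nu[F]F$ with
\[
Q_+(F,G)=\int_{\R^3}\!\int_{\mathbb S^2}|w|F(v')G(v_*')\,d\sigma dv_*,\qquad \nu[F]=\int_{\R^3}|w|F(v_*)\,dv_* .
\]
Here $w=v-v_*$, $d\sigma$ is the uniform probability measure, $v'=\frac12(v+v_*+|w|\sigma)$ and $v'_*=v+v_*-v'$. The far field is a Maxwellian
\[
M_\infty=M_{\rho,u,T}:=\rho(2\pi T)^{-3/2}e^{-|v-ue_3|^2/2T},
\]
with Mach number $\Ma=|u|/\sqrt{5T/3}$. The wall evaporates if $u>0$ and condenses if $u<0$. The classical choice of $\varphi$ is a Maxwellian at rest.

Sone, Aoki and their collaborators computed which far fields occur for this choice, mostly with the BGK model; see \cite{Sone} and the survey \cite{BGS}. They found a curve of evaporating states with $0<\Ma\le1$, a surface of subsonic condensing states, and an open region of supersonic condensing states. These sets are the boundary conditions for the Euler equations at a phase interface. Most of the corresponding solutions are far from equilibrium, and their existence has been an open problem.

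The rigorous theory is largely perturbative. The linearized problem was solved by Bardos-Caflisch-Nicolaenko \cite{BCN} and Coron-Golse-Sulem \cite{CGS}. Ukai-Yang-Yu \cite{UYY} treated \eqref{P} for $\varphi$ close to $M_\infty$. The transitions near $\Ma=0$ and $\Ma=1$ were studied by Liu-Yu \cite{LY}, and the first of them also by Bernhoff-Golse \cite{BG}. At $\Ma=0$, small solutions were constructed by Golse-Perthame-Sulem \cite{GPS} for specular reflection and by Huang-Wang \cite{HW} for diffusive reflection. For large data, Bobylev-Grzhibovskis-Heintz \cite{BGH} and Sone-Takata-Golse \cite{STG} derived necessary conditions on $M_\infty$. Arkeryd-Nouri constructed $L^1$ solutions in a slab with given weighted mass \cite{AN1,AN2}, and studied the Milne problem for a truncated collision operator \cite{AN3}. We know of no existence theorem for evaporation or condensation with the full hard sphere operator and large data. Our aim is to prove such theorems.

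\smallskip

Write $v=(\vp,v_3)$. We call a measurable function $\varphi$ on $\{v_3>0\}$ \emph{admissible} if it is even in $\vp$ and $0\le\varphi\le Ce^{-b|v|^2}$ for some $C,b>0$. Pointwise statements about $F$ refer to $v_3\ne0$. A \emph{solution} on an interval is a function which is $C^1$ in $x$, solves the equation, and satisfies $0\le F\le Ce^{-b|v|^2}$ for some $C,b>0$. A \emph{layer} is a solution of \eqref{P} on $[0,\infty)$ such that $\sup_ve^{b|v|^2}|F(x,v)-M_\infty(v)|\to0$ for some $b>0$.

The fluxes
\[
J[F]=(m,P,E):=\int_{\R^3}v_3\,(1,v_3,|v|^2)F\,dv
\]
of a solution do not depend on $x$. With $h(a|b)=a\log(a/b)-a+b\geq 0$ and a Maxwellian $N$, we set
\[
\Phi(F|N)=\int_{\R^3}v_3h(F|N)\,dv,\qquad \Phi_+(\varphi|N)=\int_{v_3>0}v_3h(\varphi|N)\,dv .
\]
The Mach number conjugate to $\Ma$ across a standing shock is
\[
\Ma^*=\Big(\frac{\Ma^2+3}{5\Ma^2-1}\Big)^{1/2}\ \text{ if }\Ma>\tfrac1{\sqrt5},\qquad \Ma^*=\infty\ \text{ otherwise}.
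\]

\begin{theorem}[Evaporation]\label{thmE}
Let $\varphi$ be admissible and not a.e.\ zero.
\begin{enumerate}
\item For every $\Ma\in(0,1]$ there is an evaporating layer whose Mach number is either equal to $\Ma$ or at least $\Ma^*$. In particular, there is one with Mach number at least $1$.
\item Let the choking flux $m_*$ be the infimum of the mass fluxes of evaporating layers with Mach number at least $1$. Then $m_*>0$, and every $m_0\in(0,m_*)$ is the mass flux of a subsonic evaporating layer.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
Let $\varphi$ be a Maxwellian at rest. Then every $\Ma\in(0,\sqrt{3/7}\,]$ is the Mach number of an evaporating layer, and so is some $\Ma\in[1,\sqrt3)$.
\end{corollary}

\begin{theorem}[Condensation]\label{thmC}
Let $\varphi$ be admissible.
\begin{enumerate}
\item For all $m<0$ and $E<0$ there is a condensing layer with mass flux $m$, energy flux $E$ and $\Ma\le1$.
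\item Suppose that $\varphi$ is not a.e.\ zero. For all $u<0$ and $T>0$ with $\Ma\le\sqrt{3/5}$, there is $\rho>0$ such that $M_{\rho,u,T}$ is the far field of a layer.
\item Let $u<0$ and $s:=u^2/T>5/3$. Then $M_{\rho,u,T}$ is the far field of a layer whenever
\begin{equation}\label{crit}
\Phi_+(\varphi|M_{\rho,u,T})<\rho|u|\Delta(s),\qquad \Delta(s):=\frac52\log\frac{s+5}{4s}+\frac32\log\frac{3s-1}4 .
\end{equation}
If $\Ma\ge\sqrt{9/5}$, this holds for all sufficiently large $\rho$.
\end{enumerate}
\end{theorem}

The number $\Delta(s)$ is the jump of specific entropy across the shock with upstream state $M_{\rho,u,T}$.

\begin{theorem}\label{thmD}
If $\varphi$ is continuous, the layers constructed above extend continuously to the complement of the grazing set $\{x=0,\,v_3=0\}$. Every layer with $\Ma\notin\{0,1\}$ satisfies $|F(x,v)-M_\infty(v)|\le Ce^{-\kappa x-b|v|^2}$ for some $C,\kappa,b>0$.
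\end{theorem}

\begin{remark}
These results do not give the whole numerical diagram. We do not prove uniqueness, and we do not treat tangential drift or zero mass flux. For a Maxwellian at rest the computations indicate that supersonic evaporation is impossible. If so, Theorem \ref{thmE} yields every $\Ma\in(0,1]$, but we can exclude only $\Ma\ge\sqrt3$. For general data supersonic evaporation does occur, since a supersonic Maxwellian is itself a layer.
\end{remark}

The existence statements all follow from one result, in which a parameter is selected by a scalar condition on the fluxes.

\begin{theorem}\label{thmA}
Let $\varphi_0,\varphi_1$ be admissible and $\varphi_t=(1-t)\varphi_0+t\varphi_1$. Let $M_t=M_{\rho_t,u_t,T_t}$ depend continuously on $t\in[0,1]$, and let $\Psi:[0,1]\times\R^3\to\R$ be continuous. Assume one of the following:
\begin{itemize}
\item[(C)] $u_t<0$ for all $t$;
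\item[(E)] $u_t>0$ for all $t$, and $\varphi_0=\varphi_1$ is not a.e.\ zero.
\end{itemize}
Then there are $t\in[0,1]$ and a layer with data $\varphi_t$ whose fluxes satisfy
\begin{equation}\label{phase}
\Psi(t,J)\ge0\ \text{ if }t>0,\qquad \Psi(t,J)\le0\ \text{ if }t<1 .
\end{equation}
In case {\rm(C)}, $m$ and $E$ are those of $M_t$, and $\Phi(M_\infty|M_t)\ge0$. In case {\rm(E)}, with $\beta=u_t/T_t$,
\begin{equation}\label{Eflux}
m>0,\qquad E>0,\qquad m/\beta\le P\le m/\beta+\sqrt{mE},
\end{equation}
and $\Phi(M_\infty|N)\ge0$ for every $N=M_{\rho,u,T}$ with $u/T=\beta$.
\end{theorem}

Let us describe the proof. Its starting point is the method of Huang-Wang \cite{HW}, which builds on \cite{GPS}. They cut the half-space at $x=d$ and impose specular reflection there. The reflection fixes the fluxes of the collision invariants that are even in $v_3$, and it removes the boundary term at $x=d$ from the energy identity. This gives estimates independent of $d$, and the far field is identified only in the limit.

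A drifting Maxwellian $M$ is not invariant under reflection. We therefore reflect $F-M$ for condensation and $F/M$ for evaporation. Both conditions preserve positivity, control the fluxes, and give $\Phi(F|M)\ge0$. This inequality replaces the energy identity, and it also identifies $M_\infty$.

The main difficulty is to bound large solutions uniformly in $d$. The constant momentum flux leads to pointwise bounds on the moments of order $2$ and $5$. The density could still concentrate near $v=0$. As in \cite{AN1,AN2}, we use a mass variable and the entropy dissipation to control small velocities. Since $E\neq0$, there are always fast particles, and they dissipate much entropy in a dense region. Such a region is thus optically thin, and an integral inequality rules it out. The entropy flux then bounds the collision frequency from below.

\smallskip

Section 2 contains the proof of Theorem \ref{thmA}, and Section 3 the proofs of the other results. Facts about the collision operator and the fixed point index are collected in Appendix \ref{APP}.

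\smallskip

We write $\jv=(1+|v|^2)^{1/2}$, $\Mr v=(\vp,-v_3)$, $F_*=F(v_*)$, and so on. We extend $\varphi$ by zero and put $(m_\varphi,P_\varphi,E_\varphi)=J[\varphi]$. The entropy flux and dissipation are
\[
H(F)=\int v_3F\log F\,dv,\qquad D(F)=\frac14\iiint|w|(FF_*-F'F_*')\log\frac{FF_*}{F'F'_*}\,d\sigma dv_*dv .
\]
The letters $c,C$ stand for positive constants whose values may change.

\section{Existence for the truncated problem}

Under the assumptions of Theorem \ref{thmA}, we consider
\begin{equation}\label{slab}
\begin{cases}
v_3\partial_xF=Q(F,F),\qquad 0<x<d,\\
F(0,v)|_{v_3>0}=\varphi_t(v),\\
F(d,v)|_{v_3<0}=\alpha_t(v)F(d,\Mr v)+S_t(v),
\end{cases}
\end{equation}
where
\begin{align*}
&\alpha_t=1,\quad S_t=\Fi_{\{v_3<0\}}\big(M_t(v)-M_t(\Mr v)\big)&&\text{in case (C)},\\
&\alpha_t=e^{-2\beta|v_3|},\quad S_t=0&&\text{in case (E)}.
\end{align*}
In both cases $0\le\alpha_t\le1$, $0\le S_t\le M_t$, and $M_t$ satisfies the condition at $x=d$. In case (E), so does every Maxwellian with $u/T=\beta$.

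\subsection{A priori estimates}
Let $F$ be a solution of \eqref{slab} which is even in $\vp$. We omit the index $t$. The constants in this subsection depend only on the families $(\varphi_t)$ and $(M_t)$. They do not depend on $t$, on $d>0$, or on the Gaussian bound of $F$.

For any solution with data $\varphi$, the Cauchy-Schwarz inequality on $\{x=0,\ v_3<0\}$ gives
\begin{equation}\label{wall}
m\le m_\varphi,\qquad E\le E_\varphi,\qquad P_\varphi\le P\le P_\varphi+\sqrt{(m_\varphi-m)(E_\varphi-E)} .
\end{equation}

\begin{lemma}\label{L1}
In case {\rm(C)}, $m$ and $E$ are those of $M$. In case {\rm(E)}, \eqref{Eflux} holds. Every Maxwellian $N$ obeying the boundary condition at $x=d$ satisfies $\Phi(F(x)|N)\ge0$ on $[0,d]$. Moreover
\[
c\le|m|,|E|\le C,\qquad P+|H(F(x))|+\int_0^dD(F)\,dx\le C .
\]
\end{lemma}

\begin{proof}
In case (C), $F(d)-M$ is even in $v_3$, which proves the first claim. In case (E), let $d\pi=v_3(1-e^{-2\beta v_3})F(d,v)\,dv$ on $\{v_3>0\}$. Then
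\[
m=\int d\pi,\qquad E=\int|v|^2d\pi,\qquad P=\int v_3\coth(\beta v_3)\,d\pi .
\]
Since $1\le z\coth z\le1+z$ and $P\ge P_\varphi>0$, we obtain \eqref{Eflux}. With \eqref{wall}, in both cases $|m|\ge c$ and $|J|\le C$.

The function $h$ is jointly convex and homogeneous of degree one. Hence
\[
h(\alpha a+S\,|\,\alpha b+S)\le\alpha h(a|b)\le h(a|b),
\]
and so $\Phi(F(d)|N)\ge0$. By Lemma \ref{A3},
\[
0\le\Phi(F(x)|N)\le\Phi_+(\varphi|N)-\int_0^xD(F)\,dz .
\]
The choice $N=M$ bounds the dissipation. It also bounds $H$, because $H(F)-\Phi(F|M)$ is an affine function of $J$.

It remains to show $E\ge c$ in case (E). Take for $N$ the Maxwellian with $T=E/m$, $u=\beta T$ and $\rho=m/u$. Then
\[
0\le\Phi(F|N)=H(F)-m\log\frac{m}{(2\pi)^{3/2}\beta}+\frac52m\log T+\frac{\beta^2E+m}2-\beta P .
\]
Thus $m\log T\ge-C$, and $E=mT\ge c$.
\end{proof}

Put $\rho(x)=\int F\,dv$ and $n_k(x)=\int|v|^kF\,dv$. Since $m^2\le\rho P$, we have $\rho\ge c$. By evenness the mean velocity is $(m/\rho)e_3$, and its length is at most $U:=P/|m|\le C$. Jensen's inequality gives
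\begin{equation}\label{nu1}
\nu[F]\ge\rho\,\vartheta(v),\qquad \vartheta(v):=\max\{|\vp|,\,|v|-U\}.
\end{equation}
We use the mass variable $y=\int_0^x\rho\in[0,Y]$, in which $v_3\partial_yF=Q(F,F)/\rho$. For $0\le y_1\le y\le y_2\le Y$, integration along the backward characteristic yields
\begin{equation}\label{mild}
F(y,v)\le B(v)+\int_{y_1}^{y_2}\frac{Q_+(z,v)+Q_+(z,\Mr v)}{\rho(z)|v_3|}\,e^{-|y-z|\vartheta(v)/|v_3|}\,dz,
\end{equation}
where $Q_+=Q_+(F,F)$ and
\[
B(v)=F(y_1,\vp,|v_3|)+S(v)+\Fi_{\{y_2<Y\}}F(y_2,v).
\]
When $v_3<0$ and $y_2=Y$, we have followed the characteristic through the reflection and used $(Y-y)+(Y-z)\ge|y-z|$.

\begin{lemma}\label{L2}
We have $n_2+n_5\le C$ on $[0,d]$.
\end{lemma}

\begin{proof}
\emph{Step 1. Reduction to local averages.} Let $k\in\{2,5\}$. On the set where $|\vp|\le|v_3|$ and $|v|\le2U$ we have $|v|^k\le Cv_3^2$, so this set contributes at most $CP$ to $n_k$. Elsewhere $\vartheta\ge|v|/2$. There we use \eqref{mild} on $[0,Y]$, then \eqref{ker} and Lemma \ref{A1} with $W=|v|^k$. That lemma gives $\int Q_+|v|^k\chi\,dv\le C\rho n_k$, and so
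\[
n_k(y)\le C+C\int_0^Y|y-z|^{-1/2}e^{-|y-z|/4}n_k(z)\,dz .
\]
The part $|y-z|<\varepsilon$ is at most $C\sqrt\varepsilon\sup n_k$ and can be absorbed. With $\omega_y(z)=e^{-|y-z|/12}$ we obtain
\begin{equation}\label{avg}
\sup n_k\le C+C\sup_y\int_0^Y\omega_yn_k\,dz .
\end{equation}

\emph{Step 2. Estimate on $n_2$.} Let $Z=\int v_3|v_3|F\,dv$, so that $|Z|\le P$. By \eqref{unif}, $\int|v_3'|\,d\sigma\ge|w|/4$. Hence
\begin{align*}
\rho\,\partial_yZ&\ge\iint FF_*\Big(\frac{|w|^2}4-|w||v_3|\Big)\ge\iint FF_*\Big(\frac{|w|^2}8-2v_3^2\Big)\\
&=\frac{\rho n_2-m^2}4-2\rho P .
\end{align*}
Thus $n_2\le4\partial_yZ+9P$. We multiply by $\omega_y$, integrate by parts and use \eqref{avg} to get $n_2\le C$.

\emph{Step 3. Estimate on $n_5$.} We use an inequality of Povzner type. Let $Z_4=\int v_3|v|^4F\,dv$. By \eqref{convex}, $\int|v'|^4d\sigma\le\frac13(|v|^2+|v_*|^2)^2$. Together with \eqref{nu1} this gives
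\begin{align*}
\rho\,\partial_yZ_4&\le\iint FF_*|w|\Big(\frac23|v|^2|v_*|^2-\frac{|v|^4+|v_*|^4}6\Big)\\
&\le\frac43n_2n_3-\frac\rho3(n_5-Un_4).
\end{align*}
Since $\rho\ge c$, $n_2\le C$ and $n_3+n_4\le\varepsilon n_5+C_\varepsilon n_2$, it follows that $\partial_yZ_4\le C-n_5/6$. The boundary conditions give $Z_4(0)\le C$ and $Z_4(Y)\ge-\int|v|^5S\,dv\ge-C$. Also $|Z_4|\le n_5$. Therefore
\[
\frac16\int_0^Y\omega_yn_5\,dz\le C+\int_0^Y\omega_y'Z_4\,dz\le C+\frac1{12}\int_0^Y\omega_yn_5\,dz,
\]
and \eqref{avg} finishes the proof.
\end{proof}

\begin{lemma}\label{L3}
We have $\rho\le C$ on $[0,d]$.
\end{lemma}

\begin{proof}
\emph{Step 1. Dense regions are thin.} For $\eta>0$,
\[
|E|\le n_3\le\eta n_2+\Big(n_5\int_{|v|\ge\eta}|v|F\,dv\Big)^{1/2}.
\]
We can thus fix a constant $\eta$ such that $\int_{|v|\ge\eta}|v|F\,dv\ge c$ for all $x$. Let
\[
\Sigma=\{(v,v_*,\sigma):\ |v|\ge\eta,\ |v_*|\le\eta/2,\ |v'|\ge\eta/2,\ |v'_*|\ge\eta/2\}.
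\]
If $|v|\ge\eta$ and $|v_*|\le\eta/2$, then $|w|\ge|v|/2$. By \eqref{unif}, the other two conditions then hold with probability at least $1/2$. Hence
\[
I_1:=\int_\Sigma|w|FF_*\ge c\,(\rho-4n_2/\eta^2).
\]
Exchanging pre- and post-collisional velocities gives
\[
I_2:=\int_\Sigma|w|F'F_*'\le\iint_{|v|,|v_*|\ge\eta/2}|w|FF_*\le C .
\]
By Jensen's inequality, $4D(F)\ge(I_1-I_2)\log(I_1/I_2)$. So for every sufficiently large $\bar\rho$ we have $D(F)\ge c\rho\log\rho$ on $\{\rho>\bar\rho\}$. Lemma \ref{L1} now gives
\begin{equation}\label{thin}
|\{y:\rho(y)>\bar\rho\}|=\int_{\{\rho>\bar\rho\}}\rho\,dx\le C/\log\bar\rho .
\end{equation}

\emph{Step 2. Pointwise bound.} Suppose that $\rho(y)=\max\rho>\bar\rho$. Let $y_1,y_2$ be the endpoints of the component of $\{\rho>\bar\rho\}$ that contains $y$. Each endpoint either satisfies $\rho=\bar\rho$ or is the corresponding end of $[0,Y]$. Thus $\int B\,dv\le3\bar\rho+C$ in \eqref{mild}. We use $\vartheta\ge|\vp|$, \eqref{ker}, Lemma \ref{A1} with $W=1$, and \eqref{thin}:
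\[
\max\rho\le3\bar\rho+C+C\int_{y_1}^{y_2}\frac{\rho(z)\,dz}{|y-z|^{1/2}}\le3\bar\rho+C+\frac{C\max\rho}{\sqrt{\log\bar\rho}} .
\]
For a large fixed $\bar\rho$ the last term is absorbed.
\end{proof}

\begin{lemma}\label{L4}
We have $\nu[F]\ge c\jv$ on $[0,d]\times\R^3$.
\end{lemma}

\begin{proof}
The function $\nu[F]$ is continuous and positive, and it tends to infinity with $|v|$. Let $\nu_0=\nu[F](x,\xi)$ be its minimum. By \eqref{nu1} it suffices to show $\nu_0\ge c$, so we may assume that $\nu_0$ is small. Integration along characteristics and \eqref{Linf} give
\[
\|F\|_\infty\le\|\varphi\|_\infty+\|S\|_\infty+\sup\frac{Q_+}{\nu[F]}\le C+\frac12\|F\|_\infty+\frac C{\nu_0}\|F\|_\infty^{2/3}.
\]
Hence $\|F\|_\infty\le C\nu_0^{-3}$.

We estimate $H$ at the point $x$. Since $|\rho\xi_3-m|\le\nu_0$ and $\rho\le C$, we have $\operatorname{sgn}(m)v_3\ge c$ on the ball $O=\{|v-\xi|\le\sqrt{\nu_0}\}$. Also $\int_OF\ge\rho-\sqrt{\nu_0}\ge c$. By Jensen's inequality,
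\[
\int_{mv_3>0}|v_3|F\log^+F\,dv\ge c\log(1/\nu_0)-C .
\]
Where $mv_3<0$ we have $|v_3|\le|v-\xi|$, so
\[
\int_{mv_3<0}|v_3|F\log^+F\,dv\le\nu_0\log^+\|F\|_\infty\le C .
\]
Finally $\int|v_3|F\log^-F\,dv\le C$, because $F\log^-F\le|v|^2F+e^{-|v|^2}$. Altogether $|H(F(x))|\ge c\log(1/\nu_0)-C$, and Lemma \ref{L1} gives $\nu_0\ge c$.
\end{proof}

\subsection{Approximate solutions and uniform estimates}

\begin{lemma}\label{L5}
There are $A,R,b>0$ with the following property. For every $d>0$ there are $t\in[0,1]$ and a solution of \eqref{slab}, even in $\vp$, which satisfy \eqref{phase} and
\begin{equation}\label{ub}
0\le F\le Re^{-b|v|^2},\qquad \nu[F]\ge\jv/A .
\end{equation}
\end{lemma}

\begin{proof}
Let $F_t^0=\varphi_t+\alpha_t\,\varphi_t\circ\Mr+S_t$ be the collisionless solution. It is nonzero and depends continuously on $t$ in $L^1(\jv^3dv)$. By Lemmas \ref{L2}--\ref{L4} we can fix $A$, independent of $d$, such that
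\begin{equation}\label{U}
\sup_x\int\jv^2G\,dv<A,\qquad \inf_{x,v}\,\nu[G]/\jv>1/A
\end{equation}
whenever $G$ is some $F_t^0$ or an even solution of \eqref{slab}.

Let $X=C([0,d];L^1(\jv^3dv))$. Let $\mathcal K$ be the closed convex set of all $G\in X$ which are even in $\vp$ and satisfy
\[
0\le G\le Re^{-b|v|^2},\qquad \sup_x\int_{|v|>\lambda}Ge^{2b|v|^2}dv\le1 .
\]
The constants $b,\lambda,R$ are chosen below. The conditions \eqref{U} define a convex, relatively open subset $\mathcal U$ of $\mathcal K$. For $G\in\overline{\mathcal U}$ and $\tau,t\in[0,1]$, let $F$ solve
\[
v_3\partial_xF+\tau\nu[G]F=\tau Q_+(G,G)
\]
with the boundary conditions of \eqref{slab}. It is obtained by explicit integration, first for $v_3>0$ and then for $v_3<0$.

\emph{Step 1. The tail bound.} Set $n=2b\lambda^2$ and assume $2be^n\le1$. Then $e^{2b|v|^2}\le\jv^2$ for $|v|\le\lambda$, so $\int Ge^{2b|v|^2}dv\le A+1$. Let $W=\Fi_{\{|v|>\lambda\}}e^{2b|v|^2}$ and $\mathcal E=|v|^2+|v_*|^2$. We have $W(v')=0$ unless $\mathcal E>\lambda^2$. Hence \eqref{convex} gives
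\[
\Big(\int W(v')^8d\sigma\Big)^{1/8}\le(8n)^{-1/8}e^{2b\mathcal E}.
\]
Put $k(p)=(2/p)^{1/2}e^{-p/2}$. As in \eqref{mild}, for $\tau>0$ the bound $\nu[G]\ge|v|/A$ and \eqref{ker} yield
\[
F\le F^0_t+\chi(v)\int_0^d\tau k\Big(\frac{\tau|x-z|}A\Big)\big(Q_+(G,G)(z,v)+Q_+(G,G)(z,\Mr v)\big)dz .
\]
For $\tau=0$ we have $F=F_t^0$. By Lemma \ref{A1}, in either case
\[
\int FW\,dv\le\int F_t^0W\,dv+CA(A+1)^2n^{-1/8}.
\]
We fix $n$ so that the last term is at most $1/2$. Then we take $b$ so small, and hence $\lambda$ so large, that $\int F^0_tW\,dv\le1/2$ and $F_t^0e^{b|v|^2}$ is bounded, uniformly in $t$.

\emph{Step 2. The pointwise bound.} Let $\tilde G=Ge^{b|v|^2}\le R$. Then $\int\jv\tilde G\,dv\le A_1$, where $A_1$ depends only on $A$ and $b$. Thus $\nu[\tilde G]\le A_1\jv\le AA_1\nu[G]$. Conservation of energy and \eqref{Linf} give
\[
e^{b|v|^2}Q_+(G,G)\le Q_+(\tilde G,\tilde G)\le\big(\varepsilon RAA_1+C_\varepsilon AR^{2/3}A_1^{4/3}\big)\nu[G].
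\]
Take $\varepsilon=1/(4AA_1)$. For large $R$ the right side is at most $\frac R2\nu[G]$, and $\varphi_t,S_t\le\frac R2e^{-b|v|^2}$. It follows that $e^{b|v|^2}F\le R/2$ for $v_3>0$, and then that $e^{b|v|^2}F\le R$ for $v_3<0$. Hence $F\in\mathcal K$ and $F_t^0\in\mathcal U$. None of the constants depends on $d$.

\emph{Step 3. Compactness.} By Lemma \ref{A2}, the functions $Q_+(G,G)(x,\cdot)$ and $\nu[G](x,\cdot)$ are bounded and equicontinuous on compact sets, uniformly in $G$ and $x$. The explicit formula for $F$ therefore has the form
\[
F=\varphi_t(\vp,|v_3|)F_1+F_2,
\]
where $F_1,F_2$ are bounded and equicontinuous on compact subsets of $[0,d]\times\{v_3\ne0\}$, uniformly in $(\tau,G,t)$. By the Arzel\`a-Ascoli theorem and the Gaussian bound, $F$ ranges in a relatively compact subset of $X$. If $(\tau,G,t)$ converges, then $F$ converges pointwise by Lemma \ref{A2} and dominated convergence, and hence in $X$.

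\emph{Step 4. The fixed point.} Let $\Pi$ be the projection of $\R$ onto $[0,1]$. Define
\[
\mathcal T_\tau(G,t)=\big(F,\ \Pi(t+\Psi(t,J[G(0)]))\big).
\]
This is a compact homotopy from $\overline{\mathcal U}\times[0,1]$ to $\mathcal K\times[0,1]$. At a fixed point with $\tau=0$ we have $G=F_t^0$. At a fixed point with $\tau>0$, a rescaling of $x$ turns $G$ into a solution of \eqref{slab} on $[0,\tau d]$. In both cases \eqref{U} holds. So no fixed point lies on the relative boundary $\partial\mathcal U\times[0,1]$.

The map $\mathcal T_0$ takes values in the convex set $\mathcal U\times[0,1]$, so a linear homotopy to a constant shows that its index is $1$. Therefore $\mathcal T_1$ has a fixed point. The identity $t=\Pi(t+\Psi(t,J))$ is equivalent to \eqref{phase}.
\end{proof}

\subsection{Proof of Theorem \ref{thmA}}

\emph{Step 1. The limit $d\to\infty$.} Let $(F_d,t_d)$ be given by Lemma \ref{L5}. Since $|v_3\partial_xF_d|\le C\jv e^{-b|v|^2}$, the maps $x\mapsto F_d(x)\in L^1$ are equicontinuous. Along a sequence $d\to\infty$ we thus have $t_d\to t$ and $F_d(x)\to F(x)$ weak-$*$ for every $x$. By Lemma \ref{A2}, $Q_+(F_d,F_d)$ and $\nu[F_d]$ converge locally uniformly in $(x,v)$ to the continuous functions $Q_+=Q_+(F,F)$ and $\nu=\nu[F]$.

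For $v_3<0$, the contribution of the boundary $x=d$ to $F_d(x,v)$ is at most $Re^{-(d-x)/A}$. Hence $F_d$ converges pointwise to
\begin{equation}\label{half}
F(x,v)=\Fi_{\{v_3>0\}}\varphi_t(v)e^{-\mathcal V(\zeta_0)}+\int_0^{\zeta_0}e^{-\mathcal V(\zeta)}Q_+(x-\zeta v_3,v)\,d\zeta .
\end{equation}
Here $\mathcal V(\zeta)=\int_0^\zeta\nu(x-\zeta'v_3,v)\,d\zeta'$, and $\zeta_0=x/v_3$ if $v_3>0$, $\zeta_0=\infty$ otherwise. So $F$ is a solution on $[0,\infty)$ with data $\varphi_t$. By dominated convergence, \eqref{phase}, \eqref{ub}, and the statements of Lemma \ref{L1} on $J$, $H$ and $\Phi$ pass to the limit.

Formula \eqref{half} also makes sense for $v_3=0$. If $\varphi_t$ is continuous, it defines a continuous function off the grazing set.

\emph{Step 2. The far field.} Let $x_j\to\infty$. By the same compactness argument and \eqref{half}, a subsequence of $F(x_j+\cdot,\cdot)$ converges locally uniformly on $\R\times\R^3$ to a solution $F^\infty$ with fluxes $J$. The function $H(F(x))$ is monotone and bounded, so $H(F^\infty(x))$ is constant. Lemma \ref{A3} gives $D(F^\infty)=0$ for a.e.\ $x$. Then $Q(F^\infty,F^\infty)=0$, and $F^\infty$ is independent of $x$. It is nonzero because $m\ne0$, so it is a Maxwellian. By evenness its mean velocity is parallel to $e_3$.

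At most two such Maxwellians have fluxes $J$; see \eqref{fanno} below. The $\omega$-limit set of the continuous, precompact curve $x\mapsto F(x)\in L^1$ is connected. It is therefore a single Maxwellian $M_\infty$. Locally uniform convergence and \eqref{ub} give $\sup_ve^{b|v|^2/2}|F(x,v)-M_\infty(v)|\to0$. Letting $x\to\infty$ in $\Phi(F(x)|N)\ge0$ completes the proof. \qed

\section{Proofs of the main results}

By Lemma \ref{A3}, every layer with data $\varphi$ satisfies, for every Maxwellian $N$,
\begin{equation}\label{ent}
\Phi(M_\infty|N)+\int_0^\infty D(F)\,dx\le\Phi_+(\varphi|N).
\end{equation}

\subsection{Maxwellians with given mass and energy fluxes}
Fix $m,E$ with $mE>0$. The Maxwellians with these fluxes form a curve $N_s$, the Fanno line of gas dynamics. It is parametrized by $s=u^2/T=\frac53\Ma^2\in(0,\infty)$, with $T=E/(m(s+5))$ and $\rho u=m$. Put
\[
q(s)=\sqrt{s(s+5)},\qquad \mu(s)=\frac{s(s+5)}{(s+1)^2}.
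\]
On this curve
\begin{equation}\label{fanno}
\frac{|u|}T=q(s)\sqrt{\frac mE},\qquad P=P(s):=\sqrt{\frac{mE}{\mu(s)}},\qquad H=m\log\frac{(s+5)^2}{\sqrt s}+\text{const}.
\end{equation}
Since $\mu'=(5-3s)/(s+1)^3$, the function $\mu$ increases from $0$ to $25/16$ on $(0,5/3]$ and then decreases to $1$. For $s>1/3$ we have $\mu(s)=\mu(s^*)$, where $s^*=(s+5)/(3s-1)$ corresponds to $\Ma^*$. We put $s^*=\infty$ for $s\le1/3$.

With $u,T$ those of $N_s$, we have
\[
\Phi(N_r|N_s)=H(N_r)-H(N_s)-\frac uT\,(P(r)-P(s)).
\]
Differentiating in $r$ gives
\[
\Phi(N_r|N_s)=m\Lambda(r,s),\qquad \Lambda(r,s)=\int_s^r(q(z)-q(s))\frac{3z-5}{2q(z)^3}\,dz .
\]
We will use the following properties.
\begin{itemize}
\item[(a)] Let $r\ne s$. Then $\Lambda(r,s)<0$ if $r,s\le5/3$, and $\Lambda(r,s)>0$ if $r,s\ge5/3$.
\item[(b)] $\Lambda(\cdot,s)$ is increasing on $(0,5/3]$ if $s>5/3$, and on $[5/3,\infty)$ if $s<5/3$.
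\item[(c)] For $s>5/3$, $\Lambda(s,s^*)=-\Lambda(s^*,s)=\Delta(s)$, and $\Delta$ is positive and increasing.
\end{itemize}
The first two follow from the sign of the integrand. The third follows from \eqref{fanno}, $P(s)=P(s^*)$, $\Delta(5/3)=0$ and $\Delta'(s)=(3s-5)^2/(2s(s+5)(3s-1))$.

\subsection{Proof of Theorem \ref{thmE}}
Let $s\in(0,5/3]$ and $m_0>0$. We apply case (E) of Theorem \ref{thmA} with $M_t=M_{1,\beta,1}$, $\beta=(1-t)\beta_0+t\beta_1$, and
\[
\Psi=\min\{q(s)^2m-\beta^2E,\ \ \mu(s)P^2-mE,\ \ m_0-m\}.
\]
By \eqref{Eflux} and \eqref{wall},
\[
\min\Big\{\frac{\beta P_\varphi}2,\frac{P_\varphi^2}{4E_\varphi}\Big\}\le m\le\beta\big(P_\varphi+\sqrt{m_\varphi E_\varphi}\big).
\]
So for small $\beta_0$, the value $t=0$ would give $\Psi>0$. If $\beta\ge2m_\varphi/P_\varphi$, then $mE\ge P_\varphi^2/4$, and hence $E/m\ge P_\varphi^2/(4m_\varphi^2)$. So for large $\beta_1$, the value $t=1$ would give $\Psi<0$. With these choices, \eqref{phase} forces $0<t<1$ and $\Psi=0$.

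Write $M_\infty=N_r$ on the curve determined by $m$ and $E$. Define $s'$ by $q(s')^2=\beta^2E/m$, so that $N_{s'}$ has $u/T=\beta$. The equality $\Psi=0$ says that
\begin{equation}\label{three}
s'\le s,\qquad \mu(r)\le\mu(s),\qquad m\le m_0,
\end{equation}
with at least one equality. Theorem \ref{thmA} also gives $\Lambda(r,s')\ge0$. By (a), either $r=s'$ or $r>5/3$.

For part (1), take $s=\frac53\Ma^2$ and $m_0>m_\varphi$, so that $m<m_0$. If $r=s'$, either of the other two equalities in \eqref{three} gives $r=s$. If $r>5/3$, then $\mu(r)\le\mu(s)$ gives $r\ge s^*$.

For part (2), an evaporating layer with Mach number at least $1$ has $mE>P^2$. By \eqref{wall}, $m_*\ge P_\varphi^2/E_\varphi>0$. Now take $s=5/3$ and $m_0<m_*$. Since $m<m_*$, we have $r<5/3$, and so $r=s'$. The first two inequalities in \eqref{three} are then strict, and $m=m_0$. \qed

\subsection{Proof of Corollary \ref{cor}}
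Since $(\sqrt{3/7})^*=\sqrt3$, it suffices to exclude evaporating layers with $s=u^2/T\ge5$. We use the entropy inequality, in the spirit of \cite{BGH,STG}. By scaling we may take $\varphi=M_{1,0,1}$ on $\{v_3>0\}$. Then $m_\varphi=(2\pi)^{-1/2}$, $P_\varphi=1/2$ and $E_\varphi=4m_\varphi$. Let
\[
N=(2\pi)^{-3/2}\exp\big(a+\tfrac34v_3-\tfrac58|v|^2\big),\qquad a=\tfrac12-\tfrac34\sqrt{\pi/2}.
\]
Subtracting $\int v_3N\,dv$ from both sides of \eqref{ent} gives
\[
m\Big(\log\frac m{e^a\Gamma}-1\Big)\le-m_\varphi+m_\varphi e^aI,\qquad I=\frac45\int_0^\infty ze^{-3z/4-5z^2/8}dz,
\]
where, with $p=\sqrt{E/m}$,
\[
\Gamma=\Gamma(s,p)=\frac{e^{3/2}\sqrt s}{(s+5)^2}\,p^4\exp\Big(\frac{3p}{4\sqrt{\mu(s)}}-\frac{5p^2}8\Big).
\]
The left side is at least $-e^a\Gamma$. Hence
\begin{equation}\label{num}
e^{-a}\le\sqrt{2\pi}\,\Gamma+I .
\end{equation}

Let $s\ge5$. Since $\mu(s)>1$, the maximum of $\Gamma(s,\cdot)$ is attained in $(0,3)$. For such $p$,
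\[
\partial_s\log\Gamma=\frac{3s-5}{2q(s)^3}\Big(\frac{3p}4-q(s)\Big)<0 .
\]
Thus $\Gamma\le\max\Gamma(5,\cdot)$. This maximum is attained at the positive root $p=2.061\ldots$ of $\frac54p^2-\frac{9}{2\sqrt{50}}p-4=0$, and it gives $\sqrt{2\pi}\,\Gamma<1.19$. With $k^2=9/20$,
\[
I=\frac{16}{25}\Big(1-ke^{k^2/2}\int_k^\infty e^{-z^2/2}dz\Big)<0.31 .
\]
Since $e^{-a}>1.55$, this contradicts \eqref{num}. \qed

\subsection{Proof of Theorem \ref{thmC}}
We use case (C) of Theorem \ref{thmA}. Both $M_t=N_s$ and $M_\infty=N_r$ lie on the curve determined by $m,E<0$, and
\begin{equation}\label{Lneg}
\Lambda(r,s)\le0 .
\end{equation}

\emph{Part (1).} Let $M_t$ be the sonic Maxwellian with the given $m,E$, and take $\varphi_t=\varphi$, $\Psi=0$. Then (a) and \eqref{Lneg} give $r\le5/3$.

\smallskip
\emph{Part (3).} Let $M_t=M:=M_{\rho,u,T}$ and $\varphi_t=(1-t)M\Fi_{\{v_3>0\}}+t\varphi$. By \eqref{crit}, (c) and convexity, there is $r_0\in(s^*,5/3)$ such that
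\[
m\Lambda(r_0,s)>\Phi_+(\varphi|M)\ge\Phi_+(\varphi_t|M)\qquad\text{for all }t .
\]
Take $\Psi=P-P(r_0)$. We claim that $M_\infty=M$.

If $t=0$, then \eqref{ent} with $N=M$ gives $D(F)=0$. So $F$ is independent of $x$, and the boundary condition gives $M_\infty=M$. Suppose that $t>0$ and $r\neq s$. By (a) and \eqref{Lneg}, $r<5/3$. Since $\Psi\ge0$, it follows that $r\le r_0$. By (b),
\[
\Phi(M_\infty|M)=m\Lambda(r,s)\ge m\Lambda(r_0,s)>\Phi_+(\varphi_t|M),
\]
which contradicts \eqref{ent}. This proves the claim. Now $\Psi=P(s^*)-P(r_0)>0$, so $t=1$ by \eqref{phase}.

Next fix $u,T$ with $s\ge3$, that is $\Ma\ge\sqrt{9/5}$. Then
\begin{equation}\label{large}
\lim_{\rho\to\infty}\frac{\Phi_+(\varphi|M_{\rho,u,T})}{\rho|u|}=\frac1{\sqrt{2\pi s}}\int_0^\infty ze^{-(z+\sqrt s)^2/2}dz\le\frac{e^{-s/2}}{\sqrt{2\pi s^3}}<0.02 .
\end{equation}
Since $\Delta(s)\ge\Delta(3)=\frac12\log\frac{256}{243}>0.025$, condition \eqref{crit} holds for large $\rho$.

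\smallskip
\emph{Part (2).} Here $s\le1$. Take $\varphi_t=\varphi$ and $M_t=M_{\rho_t,u,T}$ with $\rho_t=(1-t)\rho_0+t\rho_1$. Let $\Psi=P-\rho_t(u^2+T)$, and choose $\rho_0(u^2+T)<P_\varphi$. Then \eqref{wall} and \eqref{phase} exclude $t=0$. Hence $P(r)\ge P(s)$, that is, $r\le s$ or $r\ge s^*$. In the second case (b) and (c) give $\Lambda(r,s)\ge\Delta(s^*)>0$, against \eqref{Lneg}.

So $r\le s\le1=3^*$. By \eqref{ent}, (b) and (c),
\[
\Phi_+(\varphi|N_3)\ge m\Lambda(r,3)\ge|m|\Delta(3).
\]
The velocity and temperature of $N_3$ depend only on $u$ and $T$, and its density is proportional to $\rho_t$. If $\rho_1$ is large, \eqref{large} therefore excludes $t=1$. Thus $\Psi=0$, $r=s$ and $M_\infty=M_t$. \qed

\subsection{Proof of Theorem \ref{thmD}}
Continuity was shown after \eqref{half}. For the decay we combine a weighted energy estimate under flux constraints, as in \cite{HW}, with a splitting of the kind introduced by Caflisch \cite{Ca}. The splitting is needed because $F/\sqrt{M_\infty}$ may not be square integrable.

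Let $M=M_\infty$, $f=F-M$, $\nu=\nu[M]$ and $Kf=2Q_+(M,f)-M\nu[f]$. Then
\[
v_3\partial_xf+\nu f=Kf+Q(f,f).
\]
Put $|f|_\gamma=\sup_ve^{\gamma|v-ue_3|^2}|f|$. Fix $0<\gamma_1<\frac1{4T}<\gamma_2<\frac1{2T}$ such that $|f(x)|_{\gamma_1}\to0$. For $i=1,2$ and $\varepsilon>0$,
\begin{equation}\label{K}
\begin{gathered}
|Kf|_{\gamma_i}\le C|f|_{\gamma_i},\qquad |\nu^{-1}Q(f,f)|_{\gamma_1}\le C|f|_{\gamma_1}^2,\\
\|Kf\|_\infty\le\varepsilon|f|_{\gamma_1}+C_\varepsilon\|f\|_{L^2}.
\end{gathered}
\end{equation}
The first two bounds follow from conservation of energy. For the first we also use $|w|\int e^{-c(v_3'-u)^2}d\sigma\le C$, which follows from \eqref{unif}. For the third, \eqref{carl} and the boundedness of the plane integrals of $M$ give $|Kf(v)|\le C\int(|v-\xi|^{-1}+\langle\xi\rangle)|f(\xi)|\,d\xi$.

\emph{Step 1. Splitting.} We work on $[x_0,\infty)$ and set $\delta=\sup_{x\ge x_0}|f(x)|_{\gamma_1}\le1$. For small $\kappa>0$ and any $\ell>0$, let
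\[
\theta(x)=e^{\kappa\min\{x-x_0,\ell\}},\qquad \tn f_i=\sup_{x\ge x_0}\theta(x)|f(x)|_{\gamma_i}.
\]
The constants below do not depend on $x_0$ or $\ell$. Let $\mathcal Sg$ be the bounded solution of $(v_3\partial_x+\nu)\mathcal Sg=g$ with zero incoming data at $x_0$. If $\kappa|v_3|\le\nu/2$, then $\tn{\mathcal Sg}_i\le2\tn{g/\nu}_i$.

Write $K=K^>+K^<$ with $K^>=\Fi_{\{|v|>\lambda\}}K$. By \eqref{K} we can fix $\lambda$ so that $\mathcal SK^>$ has norm at most $1/2$ for $i=1,2$. Let $f^0=\Fi_{\{v_3>0\}}e^{-\nu(x-x_0)/v_3}f(x_0,v)$. Then $f=f_1+f_2$, where
\[
f_1=(I-\mathcal SK^>)^{-1}\big(f^0+\mathcal SQ(f,f)\big),\qquad f_2=(I-\mathcal SK^>)^{-1}\mathcal SK^<f .
\]
By \eqref{K},
\begin{equation}\label{f12}
\tn{f_1}_1\le C\delta+C\delta\tn f_1,\qquad \tn{f_2}_2\le\tfrac14\tn f_1+C\sup_{x\ge x_0}\theta(x)\|f(x)\|_{L^2}.
\end{equation}

\emph{Step 2. Energy estimate.} The function $g=f_2/\sqrt M$ is bounded in $L^2(\nu\,dv)$, whose norm we denote by $\|\cdot\|_\nu$. It has zero incoming data and solves
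\[
v_3\partial_xg+\mathbf Lg=M^{-1/2}K^<f_1,\qquad \mathbf Lg:=\nu g-M^{-1/2}K(\sqrt Mg).
\]
Let $\mathbf P$ be the orthogonal projection onto $\ker\mathbf L$. It is classical \cite{CIP} that $\langle\mathbf Lg,g\rangle\ge c\|(\mathbf{I-P})g\|_\nu^2$.

The fluxes of all five collision invariants vanish for $f$. Hence $\|\mathbf P(v_3g)\|_{L^2}\le C|f_1|_{\gamma_1}$. The eigenvalues of $\mathbf Pv_3\mathbf P$ on $\ker\mathbf L$ are $u$ and $u\pm\sqrt{5T/3}$, see \cite{CGS}, and none of them is zero. It follows that $\|g\|_\nu\le C\|(\mathbf{I-P})g\|_\nu+C|f_1|_{\gamma_1}$. Therefore
\[
\frac d{dz}\int v_3g(z)^2dv+c\|g(z)\|_\nu^2\le C|f_1(z)|_{\gamma_1}^2 .
\]
We multiply by $e^{-4\kappa|x-z|}$ and integrate over $z\geq x_0$. The boundary term has the good sign, and for small $\kappa$ the derivative of the weight is absorbed. This gives
\[
\int_x^{x+1}\|f(z)\|_{L^2}^2dz\le C\theta(x)^{-2}\tn{f_1}_1^2 .
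\]

\emph{Step 3. Conclusion.} The equation gives $|\nu^{-1}v_3\partial_xf|_{\gamma_1}\le C|f|_{\gamma_1}$. Separating $|v_3|\le z-x$ from $|v_3|>z-x$, we get
\[
\theta(x)\|f(x)-f(z)\|_{L^2}\le C\sqrt{z-x}\;\tn f_1\qquad\text{for }x\le z\le x+1 .
\]
Averaging over $z\in[x,x+\eta]$ yields
\[
\theta(x)\|f(x)\|_{L^2}\le C\eta^{1/2}\tn f_1+C\eta^{-1/2}\tn{f_1}_1 .
\]
For a small fixed $\eta$, \eqref{f12} now gives $\tn f_1\le C\delta+C\delta\tn f_1$. The norm $\tn f_1$ is finite because $\theta$ is bounded. We take $x_0$ so large that $C\delta\le1/2$, and let $\ell\to\infty$. \qed

\appendix
\section{Some auxiliary results}\label{APP}

Fix $v,v_*$ and let $\mathcal E=|v|^2+|v_*|^2$. Every component of $\sigma$ is uniformly distributed on $[-1,1]$, and $|v'|^2=\frac12\mathcal E+\frac12|w|(v+v_*)\cdot\sigma$. Hence, under $d\sigma$,
\begin{equation}\label{unif}
\begin{gathered}
v_3'\text{ is uniform on an interval of length }|w|,\\
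|v'|^2\text{ is uniform on a subinterval of }[0,\mathcal E]\text{ centered at }\mathcal E/2 .
\end{gathered}
\end{equation}
The intervals may be degenerate. For convex $\psi$ we obtain the inequality used by Bobylev \cite{Bo},
\begin{equation}\label{convex}
\int\psi(|v'|^2)\,d\sigma\le\frac1{\mathcal E}\int_0^{\mathcal E}\psi(z)\,dz .
\end{equation}
Let $\chi(v)=(|v_3||\vp|)^{-1/2}$. Since $e^{-z}\le z^{-1/2}$, for $p>0$ we have
\begin{equation}\label{ker}
\frac{e^{-p|\vp|/|v_3|}}{|v_3|}\le\frac{\chi(v)}{\sqrt p},\qquad \frac{e^{-p|v|/|v_3|}}{|v_3|}\le\sqrt{\frac2p}\,e^{-p/2}\chi(v).
\end{equation}

\begin{lemma}\label{A1}
There is an absolute constant $C$ such that, for all $G,W\ge0$,
\[
\int Q_+(G,G)W\chi\,dv\le C\iint GG_*\Big(\int W(v')^8d\sigma\Big)^{1/8}dvdv_* .
\]
\end{lemma}

\begin{proof}
The left side equals $\iiint GG_*|w|W(v')\chi(v')$. The function $\chi$ is homogeneous of degree $-1$. By H\"older's inequality it thus suffices to bound $\int\chi(\xi+\sigma)^{8/7}d\sigma$ uniformly in $\xi\in\R^3$.

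The set $\{|\xi_3+\sigma_3|<\varepsilon\}$ has measure at most $\varepsilon$. The variable $\sigma_\parallel$ has density $(2\pi)^{-1}(1-|z|^2)^{-1/2}$ on the unit disc. A disc of radius $\varepsilon\le1/8$ lies either in $\{|z|\le3/4\}$ or in a polar rectangle with sides $O(\varepsilon)$. So $\{|\xi_\parallel+\sigma_\parallel|<\varepsilon\}$ has measure at most $C\varepsilon^{3/2}$.

If $\chi(v)>p$, then $|v_3|<p^{-6/5}$ or $|\vp|<p^{-4/5}$. Hence $\{\chi(\xi+\sigma)>p\}$ has measure at most $Cp^{-6/5}$. This suffices, since $8/7<6/5$.
\end{proof}

For $\omega\in\mathbb S^2$ let $g_G(\omega)=\int_0^\infty G(v+r\omega)\,r\,dr$. Let $\mathcal Ag(\omega)$ be the mean of $g$ over the great circle orthogonal to $\omega$. In polar coordinates, Carleman's representation \cite{Car} reads
\begin{equation}\label{carl}
Q_+(G,\tilde G)(v)=2\int_{\mathbb S^2}g_G\,\mathcal Ag_{\tilde G}\,d\omega,
\end{equation}
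where $d\omega$ is surface measure. We use this formula to define $Q_+$ at every $v$. The second part of the next lemma is a form of the compactness of the gain term found by Lions \cite{Li}.

\begin{lemma}\label{A2}
For $G\ge0$ and $\varepsilon>0$,
\begin{equation}\label{Linf}
Q_+(G,G)\le\varepsilon\|G\|_\infty\nu[G]+C_\varepsilon\|G\|_\infty^{2/3}\|G\|_{L^1}^{4/3}.
\end{equation}
Let $\mathcal B=\{0\le G\le Re^{-b|v|^2}\}$, which is compact and metrizable in the weak-$*$ topology. Then $Q_+(G,G)(v)$ and $\nu[G](v)$ are continuous on $\mathcal B\times\R^3$.
\end{lemma}

\begin{proof}
By the Funk-Hecke formula, $\mathcal A$ acts on spherical harmonics of degree $n$ as multiplication by the value at $0$ of the $n$-th Legendre polynomial. These values tend to $0$. So $\mathcal A$ is compact on $L^2(\mathbb S^2)$, and separating finitely many harmonics gives
\[
2\langle g,\mathcal Ag\rangle\le\varepsilon\|g\|_{L^2}^2+C_\varepsilon\|g\|_{L^1}^2 .
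\]
For $g=g_G$ we have
\[
g(\omega)^2=2\int_0^\infty G(v+r\omega)\,r\int_0^rG(v+r'\omega)\,r'dr'dr\le\|G\|_\infty\int_0^\infty G(v+r\omega)\,r^3dr .
\]
Thus $\|g\|_{L^2}^2\le\|G\|_\infty\nu[G](v)$. Also $\|g\|_{L^1}=\int G(\xi)|v-\xi|^{-1}d\xi\le C\|G\|_\infty^{1/3}\|G\|_{L^1}^{2/3}$. This proves \eqref{Linf}.

If $(G_j,v_j)\to(G,v)$ in $\mathcal B\times\R^3$, the corresponding functions $g_j$ are bounded in $L^2(\mathbb S^2)$ and converge weakly to $g$. Compactness of $\mathcal A$ gives $\langle g_j,\mathcal Ag_j\rangle\to\langle g,\mathcal Ag\rangle$. The claim for $\nu$ is immediate.
\end{proof}

\begin{lemma}\label{A3}
For a solution on $[x_1,x_2]$, the fluxes of the collision invariants are constant, and
\[
H(F(x_2))+\int_{x_1}^{x_2}D(F)\,dx\le H(F(x_1)).
\]
The same inequality holds with $\Phi(\cdot|N)$ in place of $H$, for every Maxwellian $N$.
\end{lemma}

\begin{proof}
The Gaussian bound justifies the conservation laws. For $F_\varepsilon=F+\varepsilon e^{-b|v|^2}$ we have
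\[
v_3\partial_xF_\varepsilon=Q(F_\varepsilon,F_\varepsilon)+O(\varepsilon\jv e^{-b|v|^2}),\qquad |\log F_\varepsilon|\le C(|\log\varepsilon|+\jv^2).
\]
Multiply by $1+\log F_\varepsilon$, integrate, and let $\varepsilon\to0$ using Fatou's lemma. Finally, $H(F)-\Phi(F|N)$ depends only on $J$ and $N$.
\end{proof}

We also use two classical facts. First, if $G\geq0$ is nonzero with a Gaussian bound and $D(G)=0$, then $G$ is a Maxwellian \cite{CIP}.

Second, let $\mathcal C$ be a closed convex subset of a Banach space, and let $\mathcal O\subset\mathcal C$ be bounded and relatively open. A compact map $\overline{\mathcal O}\to\mathcal C$ with no fixed point on $\partial\mathcal O$ has an integer index \cite[Section 11]{Am}. The index is invariant under compact homotopies without fixed points on $\partial\mathcal O$. It equals $1$ for a constant map with value in $\mathcal O$, and it vanishes if there is no fixed point.

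\end{document}
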